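\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\G}{\Gamma}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ta}{\tilde a}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\supp}{supp}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Spectral Measures on Hyperbolic Groups]
{Spectral Measures on Hyperbolic Groups\\ and the Lott--L\"uck Conjecture}
\author{Claude}
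\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 20F67, 47A10. Secondary: 22D25, 32B20, 58J50}
\keywords{hyperbolic groups; Novikov--Shubin invariants; Green functions; Puiseux series}

\begin{abstract}
Let $\G$ be a word hyperbolic group and $H$ a self-adjoint matrix over $\C\G$.
We prove that the trace of the resolvent of $H$ is a convergent Puiseux series
at every real point. It follows that the finite Novikov--Shubin invariants over
$\G$ are rational numbers in $(0,3/2]$. This settles the conjecture of Lott and
L\"uck for all hyperbolic groups and their subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a discrete group, $\C\G$ its group algebra and $\tau$ the canonical
trace, extended to matrices without normalization. A self-adjoint
$H\in M_N(\C\G)$ acts on $\ell^2(\G)^N$, and its {\it spectral measure} $\nu_H$
is defined by $\int f\,d\nu_H=\tau(f(H))$. For a rectangular matrix $A$ set
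$$
F_A(\lambda)=\nu_{A^*A}\big((0,\lambda^2]\big),\qquad
\alpha(A)=\liminf_{\lambda\to0^+}\frac{\log F_A(\lambda)}{\log\lambda},
$$
with $\alpha(A)=\infty^+$ when $F_A$ vanishes near $0$. This is the
{\it Novikov--Shubin invariant} of $A$. The invariants of a free
$\G$-CW-complex of finite type are those of its cellular differentials.

Lott and L\"uck conjectured that the Novikov--Shubin invariants of such a
complex, when finite, are positive rational numbers
(\cite[Section 7]{LL}, \cite[Section 2.5]{Lu}). This was proved for virtually
abelian groups by Lott \cite{Lo} and for virtually free groups by Sauer
\cite{Sa}. For general groups Grabowski disproved both positivity \cite{Gr1}
and rationality \cite{Gr2}.

On free groups and trees the resolvent is an algebraic function
\cite{Ao,Lal,Sa,ABS}, because a tree is disconnected by removing one edge. This
argument is not available for a one-ended hyperbolic group. For symmetric random
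walks on hyperbolic groups, Gou\"ezel \cite{Go} determined the singularity of the
resolvent at the top of the spectrum. More recently Muliarchyk \cite{Mu} proved
the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups,
which controls the atoms of $\nu_H$. Bordenave \cite{Bo} obtained a logarithmic
modulus of continuity for spectral measures under a geometric condition.

Here we describe $\nu_H$ near every point, for every hyperbolic group. We also
allow the entries of $H$ to lie in the larger algebra $\A$ of functions whose
$\ell^2$ norms on spheres decay exponentially.

\begin{introthm}\label{puiseux}
Let $\G$ be hyperbolic, let $H\in M_N(\A)$ be self-adjoint and let $E\in\R$.
There are $r>0$, an integer $k\ge1$ and a convergent expansion
$$
\tau\big((H-z)^{-1}\big)=\sum_{j\ge-k}c_j\,(z-E)^{j/k},
\qquad |z-E|<r,\quad \operatorname{Im}z>0 .
$$
Consequently $\nu_H$ is the sum of finitely many atoms and an absolutely
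continuous measure. The density is real analytic outside a finite set, and it is
a convergent Puiseux series on each side of each point of that set.
\end{introthm}

\begin{introthm}\label{main}
Let $\G$ be a subgroup of a hyperbolic group and let $A$ be a matrix over
$\C\G$. Either $\alpha(A)=\infty^+$, or
\begin{itemize}
\item $\alpha(A)$ is rational and $0<\alpha(A)\le 3/2$;
\item $F_A(\lambda)\sim C\lambda^{\alpha(A)}$ as $\lambda\to0^+$, for some $C>0$.
\end{itemize}
In particular the Lott--L\"uck conjecture holds for $\G$.
\end{introthm}

Thus the conjecture holds for the universal cover of every closed negatively
curved manifold. The bound $3/2$ is attained.

The proof has three parts. First, cutting the group with a Lipschitz function
gives a quadratic equation for the kernel of the resolvent. This replaces the
finite algebraic systems of \cite{Ao,Lal}. It has infinitely many unknowns, but
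it is a Fredholm equation, so it reduces to finite dimension as long as the
kernel stays bounded. The difficulty is that the kernel may blow up as $z\to E$.
Second, we show that the cokernel of $H-E$ over $\A$ has finite length, once the
eigenspace has been removed. Third, we use the finite dimensional group that
acts on the multiplicities of the composition factors to make the resolvent
bounded.

Several devices are adapted from other settings. Repeated rescaling along an
invariant subspace follows Langton's method of semistable reduction \cite{Lan}.
Generators of a module are found by maximizing a determinant, as in Lewis
\cite{Le}. The study of a kernel projection through its commutators goes back to
Linnell \cite{Li}. Corollary \ref{kernel}, on kernel projections, is close to the
subject of \cite{Mu}, and we claim no priority for it. We prove it in full and do
not use \cite{Mu}.

\section{Invariant Kernels}

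From now on $\G$ is hyperbolic, with word length $|x|$, metric $d$, spheres $S_n$
and Gromov product $(x|y)_o$. We omit $o$ when $o=e$. The indicator $\one_U$ also
denotes a multiplication operator. We write $\lesssim$ for an inequality up to a
constant factor.

\begin{defn}
A {\it kernel} is a function $F$ on $\G\times\G$ with $F(gx,gy)=F(x,y)$, whose
values are matrices or Hilbert--Schmidt operators. Let $|F|(x,y)$ be the
Hilbert--Schmidt norm of $F(x,y)$. For $c\in\R$ put
$$
a_n(F)^2=\sum_{|x|=n}|F|(x,e)^2,\quad
\|F\|_c^2=\sum_n e^{2cn}a_n(F)^2,\quad
[F]_c=\sup_n e^{-cn}a_n(F).
$$
\end{defn}

Kernels act on vector-valued functions, and they compose as operators. The trace
is $\tau(F)=\tr F(e,e)$. The {\it columns} of $F$ are the columns of
$F(\cdot,e)$. A function $f$ is identified with the one-column kernel
$f(x,y)=f(y^{-1}x)$, and $\ell^2_c$ is the space of functions with
$\|f\|_c<\infty$. In the scalar case we set $\A=\bigcup_{c>0}\ell^2_c$, and
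$M(\A)$ denotes the finite matrices over $\A$ of any size. We write $\|Z\|$ for
the operator norm, and $\|Z\|_{\HS,c}$ for the Hilbert--Schmidt norm of
$Z:\ell^2\to\ell^2_c$.

We use Haagerup's inequality \cite{H} in the form proved for hyperbolic groups in
\cite[Proposition 4.3]{OR}:
\begin{equation}\label{haag}
\big\|\one_{S_i}|F|\one_{S_j}\big\|\lesssim\sum_{|i-j|\le n\le i+j}a_n(F).
\end{equation}
It gives $\|F\|\lesssim\sum(n+1)a_n(F)$. It also bounds both $a_i(FF')$ and
$a_i(F'F)$ by a constant times $\sum_na_n(F)\sum_{|j-i|\le n}a_j(F')$. Hence
\begin{equation}\label{prod}
\|FF'\|_b,\ \|F'F\|_b\lesssim\|F\|_c\|F'\|_b,\qquad
[FF']_b,\ [F'F]_b\lesssim\|F\|_c[F']_b
\end{equation}
for $|b|<c$, with constants uniform for $|b|\le c/2$. So $\A$ is a $*$-algebra of
bounded operators.

If $F\in M_N(\A)$ is invertible on $\ell^2$, then $F^{-1}\in M_N(\A)$. This is the
Combes--Thomas argument: $e^{b|\cdot|}Fe^{-b|\cdot|}-F$ is dominated entrywise by
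$(e^{bd}-1)|F|$, whose norm tends to $0$ with $b$, so $F$ is invertible on
$\ell^2_b$ for small $b>0$. Likewise, let $p,q\in M(\A)$ be orthogonal
projections and let $T=qTp\in M(\A)$ be invertible from $p\ell^2$ to $q\ell^2$.
Then $T^{-1}=(T^*T+1-p)^{-1}T^*$ lies in $M(\A)$.

\subsection{General Results on Cutoffs}

For small $\eps>0$ the usual chain construction \cite[Chapter 7]{GH} gives a
metric $\rho$ on $\G$ with
$$
\tfrac14e^{-\eps(x|y)}\le\rho(x,y)\le e^{-\eps(x|y)}\qquad(x\ne y).
$$
We fix $\eps$ and $\rho$. The space $(\G,\rho)$ is totally bounded. The word
{\it Lipschitz} always refers to $\rho$. Two sets $U,V$ are {\it separated} if
$\rho(U,V)>0$.

Partition $\G$ into finitely many sets of $\rho$-diameter less than $1/12$. List
as $(U_l,V_l)$ the pairs of pieces containing some $x\in U_l$, $y\in V_l$ with
$x\neq y$ and $(x|y)=0$. Each pair is separated. Choose Lipschitz functions
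$0\le\chi_l\le1$ such that $\supp\chi_l$ is separated from $V_l$ and
$\supp(1-\chi_l)$ is separated from $U_l$.

If $|x|=i+j\ge1$ and $o\in S_j$ lies on a geodesic from $e$ to $x$, then
$(o^{-1}x,o^{-1})$ belongs to some $U_l\times V_l$. Therefore
\begin{equation}\label{cover}
a_{i+j}(F)^2\le\sum_l\|\one_{U_l\cap S_i}F\one_{V_l\cap S_j}\|_{\HS}^2
\qquad(i+j\ge1).
\end{equation}

Given $0<c<\eps/2$, define
$$
\ta_j(F)=\sum_re^{-c|r-j|}a_r(F),\qquad
\omega_s(F)=\sum_{n\le s}e^{-\eps(s-n)/2}a_n(F).
$$
Let $\rho|F|$ be the pointwise product. Up to the Lipschitz constant of $\chi$,
it dominates the commutator $[F,\chi]$ entrywise. By \eqref{haag} and Young's
inequality,
\begin{equation}\label{omega}
\|\one_{S_i}(\rho|F|)\one_{S_j}\|\lesssim\omega_{i+j}(F),\qquad
\sum_ie^{2ci}\omega_{i+j}(F)^2\lesssim e^{-2cj}\|F\|_c^2 .
\end{equation}

\begin{lem}\label{cut}
Let $0<c<\eps/2$, let $T,F$ be kernels with $\|T\|_c<\infty$, and let $B,V$ be
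separated sets.
\begin{itemize}
\item[a)] $\|\one_BF\one_{V\cap S_j}\|_{\HS,b}\lesssim e^{-bj}\|F\|_b$ for each
$b\in\R$.
\item[b)] For $b<c$, the operator $\rho|T|:\ell^2_{-b}\to\ell^2_c$ has norm
$\lesssim\|T\|_c$.
\item[c)] Let $\Delta(x,y)=\rho(x,y)|T|(x,y)$ if $x\in B$ or $y\in B$, and
$\Delta(x,y)=0$ otherwise. Then
\begin{align*}
\big\|\one_{S_i}\Delta|F|\one_{V\cap S_j}\big\|_{\HS}
&\lesssim\sum_k\omega_{i+k}(T)\sum_{|r-j|\le k}a_r(F),\\
\big\|\Delta|F|\one_{V\cap S_j}\big\|_{\HS,c}&\lesssim\|T\|_c\,\ta_j(F).
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
If $x\in B\cap S_i$ and $y\in V\cap S_j$, then $(x|y)$ is bounded. So $g=y^{-1}x$
has length $i+j-O(1)$, and $y^{-1}\in S_j$ lies within bounded distance of a
geodesic from $e$ to $g$. Each $g$ thus comes from boundedly many pairs, and
\begin{equation}\label{hankel}
\|\one_{B\cap S_i}F\one_{V\cap S_j}\|_{\HS}\lesssim
\sum_{\max(|i-j|,\,i+j-C)\le n\le i+j}a_n(F).
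\end{equation}
This gives a). Part b) follows by summing \eqref{omega} over $j$.

For c), choose $B^+\supset B$ separated from $V$, with $B$ separated from
$\G\setminus B^+$. Split the product $\Delta|F|$ according to the intermediate
point $w\in S_k$. For $w\in B^+$, bound the operator norm of the first factor by
\eqref{omega} and the Hilbert--Schmidt norm of the second by \eqref{hankel}. For
$w\notin B^+$, the first factor is dominated by
$\one_B|T|\one_{\G\setminus B^+}$. Bound its Hilbert--Schmidt norm by
\eqref{hankel}, and the operator norm of the second by \eqref{haag}. This proves
the first estimate, and \eqref{omega} then gives the second.
\end{proof}

Note that $\Delta$ dominates $[T,\chi]$, up to the Lipschitz constant, whenever
$\supp\chi\subset B$.

\subsection{The Quadratic Equation}

Let $p,q$ be projections and $T=qTp$, all with finite norm $\|\cdot\|_c$, where
$0<c<\eps/2$. For a kernel $F$ with $[F]_{c/4}<\infty$ set
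$$
W_l(T,F)=F[T,\chi_l]F-[p,\chi_l]F-F[q,\chi_l].
$$
If $T:p\ell^2\to q\ell^2$ has an inverse $G$, then for every Lipschitz $\chi$
\begin{equation}\label{green}
G[T,\chi]G=p[\chi,G]q=[\chi,G]+[p,\chi]G+G[q,\chi].
\end{equation}
Thus $F=G$ solves
\begin{equation}\label{quad}
\one_{U_l}F\one_{V_l}=\one_{U_l}W_l(T,F)\one_{V_l}\quad\text{for all }l .
\end{equation}
By \eqref{haag}, the operator $\one_{S_i}F:\ell^2_c\to\ell^2$ has norm
$\lesssim\ta_i(F)$. With Lemma \ref{cut} c) this gives
\begin{equation}\label{bilinear}
\|\one_{S_i}F[T,\chi_l]F'\one_{V_l\cap S_j}\|_{\HS}
\lesssim\|T\|_c\,\ta_i(F)\,\ta_j(F').
\end{equation}
This covers all three terms of $W_l$, since $F$ or $F'$ may be the identity and
$T$ may be replaced by $p$ or $q$.

\begin{lem}\label{submult}
Suppose that $[F]_{c/4}<\infty$ and that $F$ solves \eqref{quad}. Put
$$
\sigma_n=\max\Big(e^{-cn/2},\ \sup_re^{-c|r-n|/2}a_r(F)\Big).
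$$
Then $\sigma_{n+n'}\le C_0\sigma_n\sigma_{n'}$, where $C_0\geq1$ is independent of
$F$ and uniform for bounded $\|T\|_c$. In particular $F\in M(\A)$ if and only if
$C_0\sigma_n<1$ for some $n\ge1$.
\end{lem}

\begin{proof}
We have $\ta_j(F)+e^{-cj}\lesssim\sigma_j\le e^{c|j-n|/2}\sigma_n$. By
\eqref{cover} and \eqref{bilinear}, $a_{i+j}(F)\lesssim\sigma_i\sigma_j$ for
$i+j\ge1$. Every $r\ge1$ is a sum $i+j$ with $i,j\geq0$ and
$|i-n|+|j-n'|=|r-n-n'|$. Hence
$e^{-c|r-n-n'|/2}a_r(F)\lesssim\sigma_n\sigma_{n'}$. The term $r=0$ and the term
$e^{-c(n+n')/2}$ are at most $\sigma_n\sigma_{n'}$ by definition. The last
assertion follows by iteration.
\end{proof}

\section{Modules, Division and Finite Length}

All modules are right $\A$-modules, with the action given by composition of
kernels. The following lemma is proved in the Appendix.

\begin{lem}\label{decay}
Let $0<c<\eps/2$ and let $T$ be a kernel with finitely many rows, at most
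countably many columns, and $\|T\|_c<\infty$. Assume that
$I=T\ell^2\cap\ell^2_c$ is closed in $\ell^2_c$. For $f\in I$ let $T^\dagger f$ be
the solution of $Ty=f$ orthogonal to $\ker T$. Then $T^\dagger$ is bounded from
$I$ to $\ell^2_b$ for some $b>0$.
\end{lem}

\begin{lem}\label{lewis}
Let $c>0$ and let $I$ be a closed subspace of $\ell^2_c(\G;\C^N)$. There is a
kernel $T$, with at most countably many columns, all in $I$, such that
$\|T\|_c^2\le N$ and $I\subset T\ell^2$.
\end{lem}

\begin{proof}
For a positive trace class operator $\sigma=\sum\langle\cdot,t_i\rangle_c\,t_i$
on $I$, let $A(\sigma)=\sum t_it_i^*$, where the $t_i$ are regarded as kernels.
This is linear in $\sigma$, and
$\|A(\sigma)\|\lesssim\sum\|t_i\|^2_{c/2}$. The inclusion $I\to\ell^2_{c/2}$ is
compact, so $A$ is weak$^*$-to-norm continuous on bounded sets. For $\eta>0$ the
function
$$
\tau\log(\eta+A(\sigma))-\tr\sigma
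$$
is therefore weak$^*$ upper semicontinuous on bounded sets. It tends to $-\infty$
as $\tr\sigma\to\infty$, so it has a maximizer $\sigma_\eta$. Write
$A_\eta=A(\sigma_\eta)$. Adding a positive rank one operator to $\sigma_\eta$,
and rescaling $\sigma_\eta$, give
$$
\langle(\eta+A_\eta)^{-1}f,f\rangle\le\|f\|_c^2\quad(f\in I),\qquad
\tr\sigma_\eta=\tau\big(A_\eta(\eta+A_\eta)^{-1}\big)\le N .
$$
Let $\sigma$ be a weak$^*$ limit point as $\eta\to0$, and let $T=(t_i)$ be its
family of vectors. Then $\langle(s+TT^*)^{-1}f,f\rangle\le\|f\|_c^2$ for all
$s>0$. So each $f\in I$ lies in the range of $(TT^*)^{1/2}$, which is $T\ell^2$.
\end{proof}

\begin{prop}\label{division}
Let $0<c<\eps/2$ and let $J\subset\A^N$ be a submodule generated by
$J\cap\ell^2_c$. Then $J=Tp\A^m$, where $p\in M_m(\A)$ is a projection and
$T=Tp\in M(\A)$ is injective on $p\ell^2$. Moreover $J\cap\ell^2_c$ is closed in
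$\ell^2_c$, and $T^{-1}$ maps it boundedly into $\ell^2_b$ for some $b>0$.
\end{prop}

\begin{proof}
We begin with a maximal submodule $\mm$ of some $\A^m$.

{\bf Claim.} For each $b>0$, the space $\mm\cap\ell^2_b$ is closed in $\ell^2_b$.
If the columns of $S$ lie in $\mm$ and $\|S\|_b<\infty$, then
$S\ell^2\cap\A^m\subset\mm$.

No matrix with columns in $\mm$ is at distance less than $1$ from the identity,
since it would be invertible over $\A$. Let $g\in\A^m\setminus\mm$. By maximality
$1=Z+ga$, where $Z$ has columns in $\mm$ and $a$ is a row over $\A$. If
$g_k\in\mm$ and $g_k\to g$ in $\ell^2_b$, then $Z+g_ka\to1$, which is impossible.

Suppose next that $g\in S\ell^2$, and put $\widehat S=(Z,S)$. By \eqref{prod} we
have $\ell^2\A\subset\ell^2$, so $\widehat S\ell^2\supset\A^m$. Lemma \ref{decay}
applies to $\widehat S$ and gives $Y$ with $\widehat SY=1$ and
$\|Y\|_{b'}<\infty$ for some $b'>0$. Keeping finitely many columns of
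$\widehat S$, we again approximate the identity by matrices with columns in
$\mm$. This proves the Claim.

Call a closed subspace $I\subset\ell^2_c$ {\it saturated} if
$S\ell^2\cap\ell^2_c\subset I$ whenever $S$ has columns in $I$ and
$\|S\|_c<\infty$. Let $I$ be the intersection of all saturated subspaces
containing $J\cap\ell^2_c$. It is saturated, so Lemma \ref{lewis} gives $T$ with
$I=T\ell^2\cap\ell^2_c$, and Lemma \ref{decay} applies.

Split $T=(T',T'')$, with $T'$ finite and $\|T''\|_c$ small. Applying $T^\dagger$
to the columns of $T''$ gives $T''=T'Y'+T''Y''$ with $Y'$ bounded and
$\|Y''\|<1$. Hence $T'\ell^2=T\ell^2$, and we may assume that $T$ has finitely
many columns, say $m$. By Lemma \ref{decay} the projection $p=T^\dagger T$ onto
$(\ker T)^\perp$ lies in $M_m(\A)$, and both $I$ and $J$ are contained in
$Tp\A^m$.

If $J\ne Tp\A^m$, the submodule $\{y\in\A^m:Ty\in J\}$ lies in a maximal
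submodule $\mm$. Put $I'=\{f\in I:T^\dagger f\in\mm\}$. This space contains
$J\cap\ell^2_c$, and it is closed by the Claim. It is also saturated. Indeed, let
$S$ have columns in $I'$ and $\|S\|_c<\infty$. If $f=Sy\in\ell^2_c$, then $f\in I$
and $T^\dagger f=(T^\dagger S)y\in\mm$ by the Claim.

Thus $I'=I$, and the columns of $p$ lie in $\mm$. So do those of $1-p$, a
contradiction. Hence $J=Tp\A^m$ and $J\cap\ell^2_c=I$.
\end{proof}

\begin{coro}\label{kernel}
Let $T\in M_{N,m}(\A)$. The orthogonal projection onto the kernel of $T$ in
$\ell^2$ belongs to $M_m(\A)$. If this kernel is zero, then for each small $c>0$
the map $T^{-1}$ is bounded from the closed subspace $T\A^m\cap\ell^2_c$ of
$\ell^2_c$ to $\ell^2_b$, for some $b>0$.
\end{coro}

\begin{proof}
Apply Proposition \ref{division} to $T\A^m$, obtaining $T_0$ and $p_0$. Then
$T=T_0Y$ and $T_0=TY'$, with $Y=p_0Y$ and $Y'=Y'p_0$ in $M(\A)$. Injectivity of
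$T_0$ gives $YY'=p_0$ and $\ker T=\ker Y$. Hence
$Y^\dagger=Y^*(YY^*+1-p_0)^{-1}$ exists in $M(\A)$, and the projection is
$1-Y^\dagger Y$. If it vanishes, then $T^{-1}=Y^\dagger T_0^{-1}$.
\end{proof}

If $T\psi=0$ and $\psi$ grows slowly, then $T\chi\psi=[T,\chi]\psi$ decays
exponentially by Lemma \ref{cut} b). It therefore defines an element of the
cokernel of $T$. The next lemma, also proved in the Appendix, says that these
elements detect $\psi$.

\begin{lem}\label{flux}
Let $p\in M_m(\A)$ be a projection and let $T=Tp\in M(\A)$ be injective on
$p\ell^2$. The following holds for all small $b>0$. If
$\psi=p\psi\in\ell^2_{-b}$, $T\psi=0$, and $T\chi\psi\in T\A^m$ for every
Lipschitz $\chi$, then $\psi=0$.
\end{lem}

\begin{prop}\label{length}
Let $H\in M_N(\A)$ be self-adjoint and injective on $\ell^2$. Then $\A^N/H\A^N$
has finite length. Each composition factor $S$ satisfies $\End_\A(S)=\C$, and it
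is the cokernel of a map $p\A^m\to q\A^{m'}$ that is injective on $p\ell^2$, for
suitable projections $p,q$.
\end{prop}

\begin{proof}
Let $J$ be finitely generated, with $H\A^N\subset J\subset\A^N$. Take $T_J,p_J$
from Proposition \ref{division} and write $H=T_JH_J$ with $H_J=p_JH_J$. Both
factors are injective, so comparison of von Neumann dimensions gives
$\tau(p_J)=N$. Thus $H_J$ has dense range in $p_J\ell^2$, and $H_J^*$ is
injective there. Let $J^\sharp$ be the module generated by the columns of
$H_J^*$. It contains $H\A^N$.

If $J_0\subset J$ are two such modules, then $T_{J_0}=T_JY$ and $H_J=YH_{J_0}$.
Here $Y:p_{J_0}\ell^2\to p_J\ell^2$ is injective with dense range, and its
cokernel over $\A$ is $J/J_0$. We get $J^\sharp\subset J_0^\sharp$. Equality
would make $Y^*$ surjective and hence $Y$ invertible. So $J\mapsto J^\sharp$
reverses strict inclusions.

Fix $0<c<\eps/2$ with $\|H\|_c<\infty$. We show that each such $J$ is generated
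by $J\cap\ell^2_c$. The module $J_0$ generated by $J\cap\ell^2_c$ contains
$H\A^N$ and is finitely generated by Proposition \ref{division}. Suppose that
$J_0\ne J$, and take $b>0$ sufficiently small. The closed subspace
$J^\sharp\cap\ell^2_b$ misses a column of $H_{J_0}^*$. By Hahn--Banach there is
$\psi\in\ell^2_{-b}$ with
$$
H_J\psi=0,\qquad\psi':=H_{J_0}\psi\ne0 .
$$
For Lipschitz $\chi$, Lemma \ref{cut} b) gives
$$
H\chi\psi=[H,\chi]\psi=T_J[H_J,\chi]\psi\in J\cap\ell^2_c\subset J_0 .
$$
Hence $H_J\chi\psi$ is in the image of $Y$ over $\A$, and so is
$Y\chi\psi'=H_J\chi\psi-Y[H_{J_0},\chi]\psi$. Since $Y\psi'=0$, Lemma \ref{flux}
gives $\psi'=0$, a contradiction.

The union of an ascending chain of such modules is therefore generated by its
elements in $\ell^2_c$. By Proposition \ref{division} it is finitely generated.
So $\A^N/H\A^N$ is Noetherian, and applying $\sharp$ shows that it is Artinian.
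The maps $Y$ present the composition factors.

Finally, $\End_\A(S)$ is a division algebra. Assign to an endomorphism the
infimum of the operator norms of its lifts to $qM(\A)q$. This is a
submultiplicative seminorm. A lift $Z$ of the identity has $\|Z\|\ge1$, since
otherwise $q-Z$ would be invertible and would induce zero on $S$. So the seminorm
is a norm, and the Gelfand--Mazur theorem applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{puiseux}, whose proof in the next section does not use the
present one.

\begin{proof}[Proof of Theorem \ref{main}]
Spectral measures do not change on passing to a larger group, so we may take $\G$
hyperbolic. The measure of
$H=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$ is symmetric, and
$F_A(\lambda)=\nu_H((0,\lambda])$. By Theorem \ref{puiseux}, on some interval
$(0,r)$ it has an integrable density given by a convergent Puiseux series. If the
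series is zero, then $\alpha(A)=\infty^+$. Otherwise its leading term gives
$F_A(\lambda)\sim C\lambda^\alpha$, with $C>0$ and $\alpha>0$ rational.

It remains to show that $\alpha\le3/2$. Let $H'$ be the sum of $H$ and its kernel
projection. Then $H'\in M(\A)$ by Corollary \ref{kernel}, and $0$ is in its
spectrum. For $0<\eta<1$ put
$$
G=(H'-i\eta)^{-1},\qquad
L=1+\sum_na_n(G)^2=1+\int\frac{d\nu_{H'}(t)}{t^2+\eta^2}.
$$
Apply Lemma \ref{submult} to $G$. The constant $C_0$ does not depend on $\eta$.
Since $\sum\sigma_n^2\lesssim L$, there is $n_0$ with $1\le n_0\lesssim L$ and
$C_0\sigma_{n_0}\le1/2$. Then $\sigma_{kn_0+j}\le2^{-k}\sigma_j$, whence
$$
\eta^{-1}=\|G\|\lesssim\sum_n(n+1)\sigma_n\lesssim n_0\sum_{j<n_0}\sigma_j
\lesssim L^2 .
$$
If $\alpha>3/2$, choose $3/2<\alpha'<\min(\alpha,2)$. Then
$L\lesssim\eta^{\alpha'-2}$, which contradicts the last estimate as $\eta\to0$.
\end{proof}

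For the free group on $s_1,\dots,s_5$ and $A=6-\sum_i(s_i+s_i^{-1})$, Kesten's
formula for the spectral density \cite{Ke} gives $\alpha(A)=3/2$.

\section{Analysis of the Resolvent}

To prove Theorem \ref{puiseux} we may take $E=0$. Let $\Pi_0\in M_N(\A)$ be the
kernel projection of $H$. Then
$$
\tau\big((H-z)^{-1}\big)=\tau\big((H+\Pi_0-z)^{-1}\big)
-\tau(\Pi_0)\Big(\frac1z+\frac1{1-z}\Big).
$$
So throughout this section we assume that $H$ is injective.

\subsection{The Normal Form}

Let $M_1,\dots,M_s$ be the distinct composition factors of $\A^N/H\A^N$, with
presentations $T_\alpha:P_\alpha\to Q_\alpha$ as in Proposition \ref{length}. Let
$V_\alpha$ be a Hilbert space whose dimension is the multiplicity of $M_\alpha$.
We add an index $0$, with $M_0=0$, $V_0=\C$, and $T_0$ the identity of
$P_0=Q_0=\A^N$. Put
$$
V=\bigoplus V_\alpha,\quad
P=\bigoplus P_\alpha\otimes V_\alpha,\quad
Q=\bigoplus Q_\alpha\otimes V_\alpha,\quad
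D=\bigoplus T_\alpha\otimes1 .
$$
Let $m=\dim V$, and let $p,q$ be the projections defining $P,Q$. Write
$Q=Q_0\oplus Q'$. A vector of $V$ is {\it homogeneous} if it lies in some
$V_\alpha$. For a graded subspace $W=\bigoplus W_\alpha$, define $P(W)$ and
$Q(W)$ in the same way as $P$ and $Q$. Graded endomorphisms of $V$ act on $P$ and
$Q$ by constant matrices, and they commute with $D$. In particular the group
$\mathcal G=\prod GL(V_\alpha)$ acts. We set $\cond(g)=\|g\|\|g^{-1}\|$.

For each $\alpha,\beta$ choose a linear complement $C_{\alpha\beta}$ in
$\Hom_\A(P_\beta,Q_\alpha)$ to the space of {\it coboundaries}
$T_\alpha Y+Y'T_\beta$, where $Y$ and $Y'$ are module maps. Let
$$
\mathcal C=\bigoplus_{\alpha,\beta}C_{\alpha\beta}\otimes\Hom(V_\beta,V_\alpha).
$$
This space is invariant under conjugation by $\mathcal G$. Call $X\in\mathcal C$
{\it nilpotent} if it is strictly upper triangular in some homogeneous basis
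of $V$.

\begin{lem}\label{normal}
For each integer $\kappa\ge1$ there are polynomials $A,B,X,R$ in $z$, with
coefficients in $M(\A)$, such that
$$
T(z):=A(z)\big((H-z)\oplus1_{Q'}\big)B(z)=D+X(z)+z^\kappa R(z).
$$
Here $A(0),B(0)$ are isomorphisms, the coefficients of $X$ lie in $\mathcal C$,
and $X(0)$ is nilpotent.
\end{lem}

\begin{proof}
The horseshoe lemma, applied to a composition series, presents $\A^N/H\A^N$ by an
upper triangular matrix $T'$ with target $Q'$ and diagonal entries $T_\alpha$.
The proof of Schanuel's lemma gives an automorphism of $\A^N\oplus Q'$ that
carries the image of $H\oplus1$ onto that of $1\oplus T'$. Both maps are
injective. Hence $H\oplus1_{Q'}$ is equivalent to $D+X_0$, with $X_0$ strictly
upper triangular in a homogeneous basis.

The $k$-th diagonal of a matrix consists of its entries $(i,i+k)$ in this basis.
For $k=1,2,\dots$ in turn, replace $D+X_0$ by $(1+Y')(D+X_0)(1+Y)$, with $Y,Y'$
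supported on the $k$-th diagonal. This adds $Y'D+DY$ to the $k$-th diagonal and
leaves the earlier ones unchanged. So we can arrange that $X_0\in\mathcal C$.

Similarly, for any $Z:P\to Q$ there are $Y,Y'$ with
$$
Z+Y'(D+X_0)+(D+X_0)Y\in\mathcal C .
$$
Indeed we can remove the coboundary parts one diagonal at a time, starting with
$k=1-m$, because the terms containing $X_0$ affect only later diagonals. For
$j=1,\dots,\kappa-1$ in turn, apply this to the coefficient of $z^j$, and multiply
by $1+z^jY'$ on the left and by $1+z^jY$ on the right.
\end{proof}

\begin{lem}\label{submodule}
Let $X\in\mathcal C$ be nilpotent and let $J$ be a submodule with
$(D+X)P\subset J\subset Q$. Then $J=Q(W)+(D+X)P$ for a graded subspace $W$ with
$XP(W)\subset Q(W)$.
\end{lem}

\begin{proof}
Suppose that $J\ne(D+X)P$. It suffices to find $0\ne v\in V_\beta$ with
$X(P_\beta\otimes v)=0$ and $Q_\beta\otimes v\subset J$. We can then pass to
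$V/\C v$ and use induction on $m$.

The cokernel of $D+X$ has a filtration whose quotients are among the $M_\alpha$.
So some $M_\beta$ with $\beta\geq 1$ embeds in $J/(D+X)P$. Lift the embedding to
maps $Y':Q_\beta\to J$ and $Y:P_\beta\to P$ with $(D+X)Y=Y'T_\beta$. For any
$Z:Q_\beta\to P$ we may subtract $(ZT_\beta,(D+X)Z)$ from $(Y,Y')$.

Take components in a homogeneous basis $v_1,\dots,v_m$ in which $X$ is strictly
upper triangular. By descending induction on $i$, we make both $Y_i$ and $Y_i'$
equal to a scalar $\lambda_i$, which is zero unless $v_i\in V_\beta$. If
$v_i\in V_\alpha$, the $i$-th row reads
$$
T_\alpha Y_i-Y_i'T_\beta=-\sum_{j>i}\lambda_jX_{ij}.
$$
The left side is a coboundary and the right side lies in $C_{\alpha\beta}$, so
both vanish. Thus $Y'_i$ induces a map $M_\beta\to M_\alpha$. By Proposition
\ref{length} this map is a scalar $\lambda_i$ if $\alpha=\beta$, and it is zero
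otherwise. Hence $Y_i'=\lambda_i+T_\alpha Z$ for some $Z$, and injectivity of
$T_\alpha$ gives $Y_i=\lambda_i+ZT_\beta$. Subtracting the pair defined by $Z$ in
position $i$ completes the step, and it does not change the positions $j>i$.

The vector $v=\sum\lambda_iv_i$ is nonzero, since the embedding is nonzero, and
it has the required properties.
\end{proof}

\subsection{Removal of the Poles}

Fix $T(z)$ as in Lemma \ref{normal}, with $\kappa=2m+4$. The operators
$gT(z)g^{-1}$, for $g\in\mathcal G$ and $z\in\C$, span a finite dimensional space
$\mathcal E$. Fix $0<c<\eps/2$ such that $p$, $q$, $D$ and all coefficients of
$A,B,X,R$ have finite norm $\|\cdot\|_c$. For small $\eta>0$ the operator
$T(i\eta)$ is invertible, and its inverse has norm $O(1/\eta)$.

The next lemma shows that a family of inverses can blow up only in a strictly
triangular way.

\begin{lem}\label{pole}
Let $T_k\in\mathcal E$ be invertible, with inverses $G_k$. Suppose that
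$T_k\to T_\infty=D+X_\infty$, where $X_\infty\in\mathcal C$ is nilpotent. Suppose
also that $b_k\to0^+$ and $\Lambda_k=[G_k]_{b_k}\to\infty$. Then there is a graded
subspace $W$, with orthogonal projection $\pi$, such that $(1-\pi)X_\infty\pi=0$
and, along a subsequence,
$$
[G_k\pi]_{b_k}+[(1-\pi)G_k]_{b_k}=o(\Lambda_k).
$$
\end{lem}

\begin{proof}
We take all limits along a free ultrafilter. By \eqref{prod},
$$
J=\{f\in Q:\ \lim\,[G_kf]_{b_k}/\Lambda_k=0\}
$$
is a submodule. It contains $T_\infty P$, because
$G_kT_\infty y=y+G_k(T_\infty-T_k)y$ for $y\in P$. Let $W$ be given by Lemma
\ref{submodule}. The columns of $q\pi$ lie in $J$, so
$[G_k\pi]_{b_k}=o(\Lambda_k)$.

Suppose that $\lim\,[(1-\pi)G_k]_{b_k}/\Lambda_k>0$. Then there are radii $n_k$
and unit vectors $h_k$ supported on $S_{n_k}$ such that the functions
$$
\psi_k=e^{-b_kn_k}\Lambda_k^{-1}G_kh_k
$$
satisfy $\lim|(1-\pi)\psi_k(e)|>0$. By \eqref{haag},
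$a_i(\psi_k)\lesssim(2i+1)e^{b_ki}$. Hence $\psi_k$ converges to some
$\psi=p\psi$ in $\ell^2_{-b}$ for every $b>0$, and $(1-\pi)\psi\ne0$. Since
$\|T_k\psi_k\|_0\le\Lambda_k^{-1}$, we have $T_\infty\psi=0$.

Let $\chi$ be Lipschitz. By Lemma \ref{cut} b), the functions
$f_k=[T_k,\chi]\psi_k$ converge in $\ell^2_c$ to $f=T_\infty\chi\psi\in Q$. By
\eqref{green},
$$
G_kf_k=e^{-b_kn_k}\Lambda_k^{-1}\,p[\chi,G_k]qh_k .
$$
From \eqref{omega} and \eqref{haag} we have
$$
\|\one_{S_i}[\chi,G_k]\one_{S_j}\|\lesssim\Lambda_ke^{b_k(i+j)},\qquad
a_j(qh_k)\lesssim e^{-c|j-n_k|}.
$$
With \eqref{prod}, these give $[G_kf_k]_{b_k}=O(1)$. Also
$[G_k(f-f_k)]_{b_k}\lesssim\Lambda_k\|f-f_k\|_c$. Therefore $f\in J$.

Put $\overline T=(1-\pi)T_\infty=(1-\pi)T_\infty(1-\pi)$ and
$\overline\psi=(1-\pi)\psi$. The operator $\overline T$ is injective on
$(1-\pi)p\ell^2$, being triangular with injective diagonal entries. We have
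$\overline T\,\overline\psi=0$ and
$$
\overline T\chi\overline\psi=(1-\pi)f\in(1-\pi)J=\overline TP
$$
for every Lipschitz $\chi$. Lemma \ref{flux} gives $\overline\psi=0$, a
contradiction.
\end{proof}

\begin{prop}\label{gauge}
There are $\eta_0,\Lambda>0$ such that, for every $0<\eta<\eta_0$, some
$g\in\mathcal G$ satisfies
$$
\|gT(i\eta)g^{-1}\|_c\le\Lambda,\qquad[gT(i\eta)^{-1}g^{-1}]_{c/8}\le\Lambda .
$$
\end{prop}

\begin{proof}
Choose finitely many $e_a\in C_{\alpha\beta}$, linearly independent for each
$(\alpha,\beta)$, such that $X(z)=\sum e_a\otimes x_a(z)$ with
$x_a(z)\in\Hom(V_\beta,V_\alpha)$. On elements of this form put
$|X|^2=\sum\|x_a\|_{\HS}^2$. We make two observations.

First, if $X$ is nilpotent, there is $h\in\mathcal G$ with $\cond(h)\le2^m$ and
$|hXh^{-1}|\le|X|/2$. Take $h=\operatorname{diag}(2,4,\dots,2^m)$ in an
orthonormal homogeneous basis in which $X$ is strictly upper triangular.

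Second, every limit of conjugates $g_kX(z_k)g_k^{-1}$ with $z_k\to0$ is
nilpotent. Indeed the traces of nonempty words in the $x_a$ are invariant under
conjugation and vanish at $z=0$, so they vanish for the limit. The nonunital
algebra generated by the limiting $x_a$ is then nilpotent, and the images of its
powers form a graded flag.

Call $g$ {\it admissible} for $\eta$ if $|gX(i\eta)g^{-1}|\le1$ and
$\cond(g)\le\eta^{1-\kappa}$. In that case
$$
gT(i\eta)g^{-1}=D+gX(i\eta)g^{-1}+O(\eta)
$$
in the norm $\|\cdot\|_c$, so these operators are uniformly bounded. Write
$G_g=gT(i\eta)^{-1}g^{-1}$.

{\bf Claim.} There are $0<b\le c/8$, $\Lambda\ge1$ and $\eta_1>0$ with the
following property. If $\eta<\eta_1$, $g$ is admissible and $[G_g]_b>\Lambda$,
then some $h\in\mathcal G$ satisfies
$$
\cond(h)\le2^{2m+2},\qquad|hgX(i\eta)(hg)^{-1}|\le1,\qquad
[G_{hg}]_b\le\tfrac12[G_g]_b .
$$

Otherwise there are counterexamples $(b_k,\eta_k,g_k)$ with $b_k\to0$,
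$\eta_k\to0$ and $\Lambda_k=[G_{g_k}]_{b_k}\to\infty$. We may assume that
$g_kX(i\eta_k)g_k^{-1}\to X_\infty$. This limit is nilpotent and
$|X_\infty|\le1$. Take $\pi$ and a subsequence from Lemma \ref{pole}. Let
$t=2^{-m-2}$ and $h_1=t\pi+(1-\pi)$. Then
$$
|h_1X_\infty h_1^{-1}|\le1,\qquad
[h_1G_{g_k}h_1^{-1}]_{b_k}\le(t+o(1))\Lambda_k .
$$
Let $h_2$ be given by the first observation for $h_1X_\infty h_1^{-1}$, and put
$h=h_2h_1$. Then $\cond(h)\le2^{2m+2}$, $|hX_\infty h^{-1}|\le1/2$ and
$[G_{hg_k}]_{b_k}\le(1/4+o(1))\Lambda_k$. So $h$ works for large $k$. This
contradiction proves the Claim.

Fix $g_0$ with $|g_0X(0)g_0^{-1}|\le1/2$. For small $\eta$ it is admissible, and
$[G_{g_0}]_b\le C/\eta$. Starting from $g_0$, apply the Claim for as long as
$[G_g]_b>\Lambda$. There can be at most $1+\log_2(C/\eta)$ steps. Hence every
element produced has
$$
\cond(g)\le C'\eta^{-2m-2}\le\eta^{1-\kappa}
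$$
when $\eta$ is small. Admissibility is therefore never lost, and the process ends
with $[G_g]_{c/8}\le[G_g]_b\le\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{puiseux}}

We use the following facts about globally subanalytic sets \cite{vdD,BM}. They
include the semialgebraic sets, and the intersection of a closed ball with an
analytic subset of a neighborhood of that ball. They are stable under finite
Boolean operations, products and projections. Each has finitely many connected
components, and these are globally subanalytic. Finally, a function on
$(0,\eta_0)$ with globally subanalytic graph is given near $0$ by a convergent
series $\sum_{j\ge j_0}c_j\eta^{j/k}$.

\begin{proof}[Proof of Theorem \ref{puiseux}]
Let $\mathcal B$ be the Banach space of kernels of the same size as
$T(i\eta)^{-1}$, with norm $\sup_n(1+n)e^{-cn/4}a_n(F)$. For each $x\ne e$ choose
$o$ on a geodesic from $e$ to $x$ with $|o|=\lfloor|x|/2\rfloor$, and choose $l$
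with $(o^{-1}x,o^{-1})\in U_l\times V_l$. For $T\in\mathcal E$ and
$F\in\mathcal B$ define a kernel by
$$
\Phi(T,F)(x,e)=W_l(T,F)(o^{-1}x,o^{-1}),\qquad\Phi(T,F)(e,e)=F(e,e).
$$
For $F\in\mathcal B$ we have
$\ta_j(F)\lesssim\|F\|_{\mathcal B}\,e^{cj/4}/(1+j)$. By \eqref{bilinear}, $\Phi$
is a sum of bounded multilinear maps into the space with norm
$\sup_n(1+n)^2e^{-cn/4}a_n(F)$. That space embeds compactly in $\mathcal B$.

So $(T,F)\mapsto F-\Phi(T,F)$ is holomorphic, and its derivative in $F$ is the
identity minus a compact operator. We use the Lyapunov--Schmidt reduction:
project onto the range of this derivative and apply the implicit function
theorem. It follows that, near each of its points, the set $\{F=\Phi(T,F)\}$ is
contained in a finite dimensional complex submanifold of
$\mathcal E\times\mathcal B$.

Let $\mathcal K$ be the set of pairs $(gT(i\eta)g^{-1},gT(i\eta)^{-1}g^{-1})$
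provided by Proposition \ref{gauge}. It is relatively compact in
$\mathcal E\times\mathcal B$, since $c/8<c/4$. By \eqref{quad}, its closure
consists of solutions of $F=\Phi(T,F)$. Thus $\mathcal K$ is covered by the images
of finitely many closed finite dimensional balls under maps
$\zeta\mapsto(T_\zeta,F_\zeta)$, each holomorphic in a neighborhood of its ball.

For each ball let $\Omega$ be the set of triples $(\eta,g,\zeta)$, with
$0<\eta<\eta_0$, $g\in\mathcal G$ and $\zeta$ in the ball, such that
$$
T_\zeta=gT(i\eta)g^{-1},\quad pF_\zeta=F_\zeta,\quad T_\zeta F_\zeta=q,\quad
(T_\zeta,F_\zeta)\text{ solves \eqref{quad}}.
$$
The first condition is semialgebraic in $(\eta,g,T_\zeta)$. The others say that a
family of holomorphic functions of $\zeta$ vanishes, so they define an analytic
set. Hence $\Omega$ is globally subanalytic.

Let $\Omega'\subset\Omega$ be the subset where $F_\zeta=T_\zeta^{-1}$. It is
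closed in $\Omega$, by continuity of inversion. It is also the subset where
$F_\zeta\in M(\A)$. Each $\sigma_n$ is continuous on $\mathcal B$, so Lemma
\ref{submult} shows that $\Omega'$ is open in $\Omega$. Thus $\Omega'$ is a union
of components of $\Omega$, and it is globally subanalytic.

Put $\gamma(z)=\tau((H-z)^{-1})$. On $\Omega'$ we have
$$
\gamma(i\eta)=\tau\big(B(i\eta)\,g^{-1}F_\zeta\,g\,A(i\eta)\big)-\tau(1_{Q'}).
$$
By \eqref{prod}, the right side is a polynomial in $\eta$, the entries of
$g^{\pm1}$, and finitely many continuous linear functionals of $F_\zeta$. By
Proposition \ref{gauge}, every $\eta\in(0,\eta_0)$ occurs in one of the finitely
many sets $\Omega'$. So the graph of $\eta\mapsto\gamma(i\eta)$ is globally
subanalytic, and $\gamma(i\eta)$ is a convergent Puiseux series near $0$. Its
exponents are at least $-1$, because $|\gamma(i\eta)|\le N/\eta$. By the identity
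theorem the series represents $\gamma$ in an upper half-disc.

The series continues holomorphically across $(-r,0)$ and $(0,r)$. By Stieltjes
inversion, $\nu_H$ has the density $\frac1\pi\operatorname{Im}\gamma(t+i0)$ on
these intervals. This density is real analytic, and on each side it is a
convergent series in $|t|^{1/k}$. The same holds around every real point.
Covering the spectrum by finitely many such neighborhoods completes the proof.
\end{proof}

\section{Appendix}

The first proof below uses only Section 2. The second also uses Corollary
\ref{kernel}.

\begin{proof}[Proof of Lemma \ref{decay}]
By the closed graph theorem, $T^\dagger:I\to\ell^2$ is bounded. Let $\Pi$ be the
projection onto $(\ker T)^\perp$ and $\Pi'=1-\Pi$. The columns of $\Pi$ are the
images under $T^\dagger$ of those of $T$, so $\sum a_n(\Pi)^2<\infty$. If
$y\in\ell^2$, $Ty\in\ell^2_c$ and $\chi$ is Lipschitz, then $T\chi y\in I$ by
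Lemma \ref{cut} b), and
\begin{equation}\label{basic}
\Pi\chi y=T^\dagger\big(\chi Ty+[T,\chi]y\big).
\end{equation}
Below, $(U,V,\chi)$ is any of the triples $(U_l,V_l,\chi_l)$.

{\it Step 1: $\Pi$ decays faster than any power.} We have
$$
\one_U\Pi\one_V=\one_U[\chi,\Pi]\one_V=\one_U(\Pi'\chi\Pi-\Pi\chi\Pi')\one_V,
$$
and \eqref{basic} gives $\Pi\chi\Pi'=T^\dagger[T,\chi]\Pi'$. Put
$u_j=\ta_j(\Pi)+e^{-cj}$. Since $[T,\chi]\one_V=-\chi T\one_V$, parts a) and c) of
Lemma \ref{cut} give
$$
\|[T,\chi]\Pi'\one_{V\cap S_j}\|_{\HS,c}\lesssim u_j .
$$
The term $\Pi'\chi\Pi$ is treated in the same way after taking adjoints, with $U$
and $1-\chi$ in place of $V$ and $\chi$. Let $\theta_i$ be the norm of
$\one_{S_i}T^\dagger:I\to\ell^2$. By \eqref{cover}, for $i+j\geq1$ and $n\geq1$,
\begin{equation}\label{two}
a_{i+j}(\Pi)\lesssim\theta_iu_j+\theta_ju_i,\qquad
\sum_{i,j\ge n}a_{i+j}(\Pi)^2\lesssim\sum_{j\ge n}u_j^2 .
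\end{equation}
The second estimate uses $\sum_i\|\one_{S_i}T^\dagger f\|_0^2\lesssim\|f\|_c^2$.
For the tails $t(n)=\sum_{r\ge n}a_r(\Pi)^2$ it implies
$n\,t(6n)\lesssim t(n)+e^{-cn}$. By induction, $t(n)=O(n^{-s})$ for every $s$.

{\it Step 2: decay passes from $\Pi$ to $T^\dagger$.} This is a hole-filling
argument. For $0\le b\le c/2$ and an integer $R\ge1$ put
$$
w(n)=(1+n)^5e^{b\min(n,R)},\qquad v(n)=(1+\min(n,R))\,e^{b\min(n,R)} .
$$
Assume that $a_n(\Pi)\le A/w(n)$ for all $n$. We claim that, if $b$ is small
enough in terms of $A$, then
\begin{equation}\label{step2}
\sum_nv(n)^2a_n(T^\dagger f)^2\le C_A\|f\|_c^2\qquad(f\in I).
\end{equation}
All constants and thresholds are independent of $R$.

Let $y=T^\dagger f$, regarded as a kernel. Since $\Pi y=y$, we have
$\chi y=\Pi\chi y+[\chi,\Pi]y$. Apply \eqref{basic} to the translates of $y$ by
the elements of $V\cap S_j$. We obtain
\begin{multline*}
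\|\chi y\one_{V\cap S_j}\|_{\HS}\lesssim\|\chi f\one_{V\cap S_j}\|_{\HS,c}
+\|[T,\chi]y\one_{V\cap S_j}\|_{\HS,c}
+\|[\chi,\Pi]y\one_{V\cap S_j}\|_{\HS}.
\end{multline*}
By \eqref{cover} and Lemma \ref{cut}, this yields
$$
\Big(\sum_{r>j}a_r(y)^2\Big)^{1/2}\lesssim
e^{-cj}\|f\|_c+\sum_r\varphi(|r-j|)\,a_r(y),
$$
where $\varphi(k)=e^{-ck}+\sum_{s\ge k}(s+1)\omega_s(\Pi)$.

We have $\omega_s(\Pi)\lesssim A/w(s)$, so $\sum v(k)\varphi(k)\lesssim1+A$. Also
$v(j)\le v(r)v(|r-j|)$. Multiply by $v(j)$, square, sum over $j$ and use Young's
inequality:
$$
\sum_ra_r(y)^2\sum_{j<r}v(j)^2\le
C_1\Big(\|f\|_c^2+\sum_rv(r)^2a_r(y)^2\Big).
$$
The constant $C_1$ depends on $A$ but not on $b$ or $R$. The right side is finite
because $v$ is bounded.

Take an integer $L\ge32C_1$ and assume that $bL\le\log2$. For $r\ge2L$ and
$r-L\le j<r$ we have $v(j)\ge v(r)/4$, so $\sum_{j<r}v(j)^2\ge2C_1v(r)^2$. The
terms with $r\ge2L$ on the right are therefore absorbed by the left side. The
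remaining terms are at most a constant times $\|y\|_0^2\lesssim\|f\|_c^2$. This
proves \eqref{step2}.

{\it Step 3: exponential decay.} Let $A(b)=\max(1,\sup_nw(n)a_n(\Pi))$. For fixed
$R$ this is finite by Step 1, and continuous in $b$. The value $A_0=A(0)$ does
not depend on $R$.

Suppose that $A(b)\le2A_0$, with $b$ small. Then $\theta_i\lesssim1/v(i)$ by
\eqref{step2}, and $u_j\lesssim1/w(j)$. Use the first estimate of \eqref{two}
with $i=\lfloor n/2\rfloor$ and $j=n-i$. It gives
$$
w(n)a_n(\Pi)\le\frac{C_2}{1+\min(\lfloor n/2\rfloor,R)}\qquad(n\geq1),
$$
with $C_2$ independent of $b$ and $R$. Fix an integer $n_0\ge C_2$ and let
$R\ge n_0$. For $n\ge2n_0$ we get $w(n)a_n(\Pi)\le1\leq A_0$. For $n<2n_0$ we have
$w(n)a_n(\Pi)\le e^{2bn_0}A_0$.

So there is $b_0>0$, independent of $R\geq n_0$, such that for $b\le b_0$ the
inequality $A(b)\le2A_0$ implies $A(b)\le\frac32A_0$. By continuity,
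$A(b_0)\le2A_0$. Now let $R\to\infty$ in \eqref{step2} with $b=b_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flux}]
We may assume that $p=1$. Indeed $\widehat T=\binom{T}{1-p}$ is injective and
kills $\psi$. If $T\chi\psi=Ty$, then
$\widehat T\chi\psi=\widehat T(py+[\chi,p]\psi)$, and $[\chi,p]\psi\in\A^m$.

Fix a small $c>0$ and put $I=T\A^m\cap\ell^2_c$. By Corollary \ref{kernel},
$T^{-1}|_I$ extends to a bounded operator $L:\ell^2_c\to\ell^2_{b_1}$ with
$b_1>0$. The same corollary, applied with $c/4$, shows that
$f\mapsto(T^{-1}f)(e)$ extends to a bounded map on $\ell^2_{c/4}$. By translation
we obtain a kernel $K$ with $\|K\|_{-c/4}<\infty$ and $Kf=T^{-1}f$ for $f\in I$.
Let $0<b<\min(b_1,c/2)$. The hypotheses on $\psi$ are invariant under
translation, so it suffices to show that $\psi(e)=0$.

{\it Step 1: a partition of unity.} For large $n$ and $o\in S_n$ put
$$
\vartheta_o(w)=\big(1-\tfrac12e^{\eps n}\rho(w,o)\big)_+,\qquad
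\chi_o=\vartheta_o\Big/\max\Big(\tfrac12,\sum_{o'\in S_n}\vartheta_{o'}\Big).
$$
If $o$ lies on a geodesic from $e$ to $w$, then $\vartheta_o(w)\ge1/2$. So
$\sum\chi_o=1$ outside a finite set. On $\supp\chi_o$ we have $(w|o)\ge n-C$, and
in particular $\chi_o(e)=0$. The supports have bounded overlap. Hence $\chi_o$ has
Lipschitz constant $O(e^{\eps n})$.

If $w\in\supp\chi_o$, hyperbolicity gives $(w'|o)\ge\min((w|w'),n)-C'$ for every
$w'$. Thus
$$
(w|w')_o=(w|w')+n-(w|o)-(w'|o)\le\big((w|w')-n\big)_++C'' .
$$
For $x=o^{-1}$ put $\chi^x(w)=\chi_o(ow)$. By the last estimate, the functions
$\chi^x$ have Lipschitz constants bounded independently of $x$ and $n$. On
$\supp\chi^x$ we have $(w|x)=n-(ow|o)\le C$. So $\rho(x,\supp\chi^x)\ge5r$ for a
fixed $r>0$.

By hypothesis $T\chi_o\psi=Ty_o$ with $y_o\in\A^m$. The function
$(1-\sum\chi_o)\psi+\sum y_o$ lies in $\A^m$ and is killed by $T$, so it is zero.
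Put $\psi^x(w)=\psi(x^{-1}w)$ and
$$
g_x=\chi^x\psi^x,\qquad f_x=Tg_x=[T,\chi^x]\psi^x\in I .
$$
Evaluating at $e$ and translating, we find
\begin{equation}\label{sumflux}
\psi(e)=-\sum_{x\in S_n}(T^{-1}f_x)(x).
\end{equation}

{\it Step 2: the sum tends to zero.} Partition $\G$ into finitely many sets of
$\rho$-diameter less than $r$, and let $U$ be one of them. Put
$$
B=\{w:\rho(w,U)\ge4r\},\qquad B^+=\{w:\rho(w,U)\ge3r\}.
$$
For $x\in U\cap S_n$ we have $\supp\chi^x\subset B$. Parts c) and a) of Lemma
\ref{cut}, applied to the kernel $\psi$, give
\begin{equation}\label{fg}
\sum_{x\in U\cap S_n}\big(\|f_x\|_c^2+\|g_x\|_{-b}^2\big)\lesssim e^{2bn}.
\end{equation}

Let $\chi'$ be Lipschitz, equal to $1$ on $U$ and supported within
$\rho$-distance $r$ of $U$. The operator $Z=[T,\chi']K+\chi'$ is bounded on
$\ell^2_c$, by \eqref{prod} and Lemma \ref{cut} b). For $f\in I$ we have
$T\chi'T^{-1}f=Zf$, so $\chi'T^{-1}f=LZf$. Moreover
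$$
Zf_x=Z_1f_x+Z_2g_x,\qquad Z_1=Z\one_{B^+},\quad
Z_2=Z\one_{\G\setminus B^+}T\one_B .
$$
Since $Z_1=[T,\chi']K\one_{B^+}$, Lemma \ref{cut} c) gives
$\|Z_1\one_{S_j}\|_{\HS,c}\lesssim e^{cj/4}$. Lemma \ref{cut} a) gives
$\|Z_2\one_{S_j}\|_{\HS,c}\lesssim e^{-cj}$. Hence $Z_1:\ell^2_c\to\ell^2_c$ and
$Z_2:\ell^2_{-b}\to\ell^2_c$ are Hilbert--Schmidt. They do not depend on $n$.

The operators $\one_{S_n}LZ_1$ and $\one_{S_n}LZ_2$, with values in $\ell^2$,
therefore have Hilbert--Schmidt norm $O(e^{-b_1n})$. By \eqref{fg} and the
Cauchy--Schwarz inequality,
$$
\sum_{x\in U\cap S_n}|(T^{-1}f_x)(x)|
=\sum_{x\in U\cap S_n}|(LZ_1f_x+LZ_2g_x)(x)|\lesssim e^{(b-b_1)n}.
$$
Summing over $U$ and letting $n\to\infty$ in \eqref{sumflux} gives $\psi(e)=0$.
\end{proof}

\end{document}
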